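\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\eps{\varepsilon}
\def\m{\mathfrak m}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\bY{\mathbf Y}
\def\bW{\mathbf W}
\def\div{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ind}{\mathbb I}

\title{Fractal clustering of inertial particles in stochastic Navier--Stokes flows}
\author{Claude}
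\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
We consider heavy particles with Stokes drag and relaxation time $\tau$, carried by the stationary solution of the Navier--Stokes equations on $\T^2$. The viscosity is arbitrary and the forcing is white in time and acts on finitely many Fourier modes. We prove that, for small $\tau$, every steady distribution of particles is singular. If the distribution is generated by an initial density, its Hausdorff dimension is $2-(\kappa/\lambda)\tau^2+o(\tau^2)$, in probability. Here $\lambda>0$ is the Lyapunov exponent of the fluid trajectories, and $\kappa$ is the time integral of the Lagrangian autocorrelation of the Laplacian of the pressure, which we show to be positive. This proves, for this model, a law predicted in the physics literature. The proof follows the Jacobian of the full second-order dynamics over long blocks of time, and it allows for caustics.
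\end{abstract}

\section{Introduction}

\subsection{Preferential concentration of heavy particles}

A small heavy particle in a fluid with velocity $u_t(x)$ obeys Newton's law with Stokes drag,
\begin{equation}\label{particle}
\dot x_t=v_t,\qquad \tau\,\dot v_t=u_t(x_t)-v_t,
\end{equation}
where $\tau>0$ is the relaxation time. When $\tau=0$ and the fluid is incompressible, a uniform cloud of particles stays uniform. When $\tau>0$, experiments and simulations show that the particles leave the vortices and gather in thin filaments. This \emph{preferential concentration} changes collision rates, and it is one of the mechanisms proposed for the growth of droplets in clouds \cite{FFS}. See \cite{BGM} for a survey.

\subsection{The inertial drift and the square law}

Maxey \cite{Max} observed that, to first order in $\tau$, the particles follow a compressible velocity field with divergence $-\tau Q$, where
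\[
Q=\tr(\nabla u)^2=-\Delta p
\]
and $p$ is the pressure. Building on this, Balkovsky, Falkovich and Fouxon \cite{BFF} and Bec \cite{Bec} predicted that the particles settle on a moving fractal set, whose codimension is of order $\tau^2$. The constant comes from a Green--Kubo formula \cite{FFS,FF}. In two dimensions, and in the form given by Fouxon \cite{Fou}, the prediction for the two leading Lyapunov exponents and for the dimension of the particle distribution reads
\begin{equation}\label{law}
\lambda_1+\lambda_2\sim-\kappa\,\tau^2,\qquad 2-\dim\sim\frac{\kappa}{\lambda}\,\tau^2,\qquad
\kappa:=\int_0^\infty\E\big[Q(u_0,X_0)\,Q(u_t,X_t)\big]\,dt.
\end{equation}
Here $X_t$ is a uniformly distributed fluid trajectory and $\lambda$ is its top Lyapunov exponent.

The derivation of \eqref{law} is formal in four respects. It replaces \eqref{particle} by a first-order equation for all times, although strong gradients make the particle velocity multivalued (these are the \emph{caustics} of \cite{FFS,WM}). It assumes linear response. It assumes $\kappa>0$. Finally, it identifies the dimension with the one given by the Kaplan--Yorke formula.

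\subsection{Earlier rigorous results}

Sigurgeirsson and Stuart \cite{SS} constructed a random attractor for \eqref{particle} when $u$ is a Gaussian field, and studied its shape numerically. For compositions of independent random diffeomorphisms, volume contraction and dimension were analyzed by Le Jan \cite{LeJ}, Baxendale \cite{Bax}, and Ledrappier and Young \cite{LY}. These results need independent increments, which \eqref{particle} does not have when $u$ solves a fluid equation. For the stochastic Navier--Stokes equations and $\tau=0$, chaos and mixing of the trajectories were proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2}. Cooperman and Rowan \cite{CR} extended them to the degenerate forcing of Hairer and Mattingly \cite{HM06}.

The closest work on concentration is by Cerrai, Flandoli and Xie \cite{CFX1,CFX2}. They consider a fixed cellular field $U=\nabla^\perp H$, multiplied by a rapidly fluctuating amplitude, and pass to a first-order limit equation. In this limit, inertia leaves a drift proportional to $-U\cdot\nabla U$, which pushes the particles to the separatrix of $H$. In \cite{CFX2} this is used to study the decay of a population of coalescing particles. To our knowledge, for particles in a Navier--Stokes flow neither \eqref{law} nor the singularity of the particle distribution had been proved.

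\subsection{Setting and main result}

We let $u$ be the stationary solution of the two-dimensional stochastic Navier--Stokes equations, with any viscosity and with finitely many forced modes; six modes are enough. We make no approximation in \eqref{particle}. The particles that were released in the remote past are described by a random measure, with spatial marginal $\rho_\omega$. Theorem \ref{main} states that $\kappa>0$, that $\lambda_1+\lambda_2=-\kappa\tau^2+o(\tau^2)$, and that
\begin{equation}\label{intro-dim}
\frac{2-\dim\rho_\omega}{\tau^2}\longrightarrow\frac{\kappa}{\lambda}\qquad\text{in probability, as }\tau\to0.
\end{equation}
The upper bound on the dimension holds almost surely and for every steady distribution. Thus any sufficiently small positive inertia confines the particles to a set of zero area.

\subsection{Strategy of the proof}

We take two ideas from \cite{CFX2}, although none of its results is used. The first is to read inertia as the drift $-u\cdot\nabla u$, whose divergence has opposite signs at the centers and at the saddles of the stream function. The second is to control the Jacobian along a trajectory one block of time after another, by conditional estimates that hold from every starting point, and to pay for the bad configurations by bounding the time spent in them. In \cite{CFX2} the sign of the contraction comes from the attraction to a fixed separatrix. Here there is no such curve, the divergence has mean zero, and the contraction appears only at second order.

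\smallskip\noindent\emph{Step 1.} In the variable $y=x+\tau v$, a particle is a fluid tracer with the additional drift $-\tau\,u\cdot\nabla u$. We solve the Poisson equation for $Q$ along tracers, as in the linear response theory of \cite{HMa}, and find that the particles see the mean value $\kappa\tau+o(\tau)$ of $Q$. The center of a cellular flow shows that $\kappa\ne0$.

\smallskip\noindent\emph{Step 2.} We use blocks of length $T=\tau^{-7}$. On most of them the linearized flow preserves a cone of slow directions, and a Riccati equation gives the contraction of areas.

\smallskip\noindent\emph{Step 3.} A caustic can throw a tangent plane out of the cone. Rare events of this kind can change Lyapunov exponents by a fixed amount \cite{Kif}. We exclude this by showing that the noise brings every plane back into the cone.

\smallskip\noindent\emph{Step 4.} The upper bound on the dimension follows by covering ellipsoids with balls, in the manner of \cite{DO,Led}.

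\smallskip\noindent\emph{Step 5.} For the lower bound we follow a curve of particles, guided by the dimension formula for surface maps \cite{You}. Because of caustics, several streams of particles may lie over one point. We separate them by labels, and we show that few labels are needed.

\subsection{Organization of the paper}

Section \ref{s2} contains the hypotheses and the main theorem. Section \ref{s3} deals with tracers and proves that $\kappa>0$. Section \ref{s4} gives the cone estimates. In Section \ref{s5} we state the estimate for one block, Proposition \ref{block}, and deduce the asymptotics of the exponents. Sections \ref{s6} and \ref{s7} prove the two bounds on the dimension. Proposition \ref{block} is proved in Section \ref{s8}, and Section \ref{s9} lists what remains open.

\section{Notation, hypotheses and main result}\label{s2}

Let $\T^2=\R^2/2\pi\Z^2$, with normalized Lebesgue measure $dx$. Let $\cH$ be the space of divergence-free, mean-zero vector fields in $H^5(\T^2)$, so that $\cH\subset C^3$. The fluid solves
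\begin{equation}\label{NS}
du_t=b(u_t)\,dt+\sum_{k\in\cZ}\sigma_k\,dB^k_t,\qquad b(u)=\nu\Delta u-u\cdot\nabla u-\nabla p.
\end{equation}
Here $\nu>0$, the $B^k$ are independent Brownian motions, and $\sigma_k=c_k\,k^\perp e_k$ with $c_k\neq0$. The functions $e_k$ and $e_{-k}$ are $\sin(k\cdot x)$ and $\cos(k\cdot x)$, in some order. We impose two conditions on the set $\cZ\subset\Z^2\setminus\{0\}$.
\begin{itemize}
\item[(H1)] $\cZ=-\cZ$ is finite, generates $\Z^2$, and contains two vectors of different lengths.
\item[(H2)] $\cZ$ contains three pairwise non-parallel vectors, two of which have the same length.
\end{itemize}
For instance, $\cZ=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$ satisfies both. Under (H1), equation \eqref{NS} has a unique invariant measure $\m_0$ \cite{HM06}. We denote by $\P$ the law of the stationary solution on $\Omega=C(\R;\cH)$, by $\vartheta_t$ the time shift, and by $\cF_t$ the $\sigma$-algebra generated by $(u_s)_{s\le t}$. The flow of \eqref{particle} on $\cX=\T^2\times\R^2$ is $\Phi^\omega_{s,t}$. The constants $\lambda$ and $\kappa$ are those in \eqref{law}, where $\dot X_t=u_t(X_t)$ and $X_0$ is uniform and independent of $u$.

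\begin{Definition}
A \emph{steady state} is an $\cF_0$-measurable random probability measure $\mu_\omega$ on $\cX$ such that $(\Phi^\omega_{0,t})_*\mu_\omega=\mu_{\vartheta_t\omega}$ a.s., for every $t$. Its marginal on $\T^2$ is $\rho_\omega$, and
\[
\dim\rho_\omega:=\inf\{\dim_{\mathrm H}E:\ E\text{ Borel},\ \rho_\omega(E)=1\}.
\]
\end{Definition}

Fix $R\ge1$. An \emph{initial law} is a probability measure $\mu_0=f_0(x,v)\,dx\,\chi(dv)$, where $f_0$ is bounded and $\chi$ is a probability measure on $\{|v|\le R\}$. Uniformly distributed particles at rest are an example.

\begin{Definition}
A steady state is \emph{physical} if, for some initial law $\mu_0$, the measure $\P(d\omega)\mu_\omega(dz)$ is a weak limit point, as $t\to\infty$, of
\begin{equation}\label{KB}
\P(d\omega)\,\frac1t\int_0^t\big((\Phi^\omega_{-s,0})_*\mu_0\big)(dz)\,ds.
\end{equation}
\end{Definition}

We measure the size of the fluid by the stationary adapted process
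\[
N_t:=\sup_{s\le t}\,e^{s-t}\big(R+\|u_s\|_{C^3}+\|b(u_s)\|_{C^1}\big).
\]
It satisfies $N_s\le e^{t-s}N_t$ for $s\le t$. By Theorem \ref{CR}(a) below, $\sup_{[0,1]}N_t$ has moments of all orders.

Throughout, $\tau$ is small, and constants $C$ do not depend on $\tau$, on time or on the initial state of the particle. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$. Unless we say otherwise, a random quantity is $O(a)$ if its $L^q$ norm is at most $C_q\,a$ for every $q<\infty$.

From now on we use the coordinates $z=(y,w)$ on $\cX$, where $w=\tau v$ and $y=x+w$. Equation \eqref{particle} becomes
\begin{equation}\label{yw}
\dot y=u_t(y-w),\qquad \dot w=u_t(y-w)-w/\tau.
\end{equation}
The following lemma identifies the inertial drift.

\begin{Lemma}\label{drift}
If the initial state is $\cF_0$-measurable and $|v_0|\le2N_0$, then $|v_t|\le2N_t$ for all $t\ge0$. Moreover $v_t-u_t(y_t)=O(\tau^{1/2}+e^{-t/\tau})$ and
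\begin{equation}\label{ydrift}
\dot y_t=u_t(y_t)-\tau\,(u_t\cdot\nabla u_t)(y_t)+O\big(\tau^{3/2}+\tau e^{-t/\tau}\big).
\end{equation}
If $u=\nabla^\perp H$, then $\div(u\cdot\nabla u)=Q=-2\det\Hess H$.
\end{Lemma}

\begin{proof}
Variation of constants gives, for $\tau\le1/3$,
\begin{equation}\label{vbound}
|v_t|\le e^{-t/\tau}|v_0|+\tfrac32\big(1-e^{-(1/\tau-1)t}\big)N_t,
\end{equation}
and the first claim follows. The process $u_t(x_t)$ is a semimartingale with drift $O(1)$ and bounded diffusion coefficients. Hence
\[
v_t-u_t(x_t)=e^{-t/\tau}\big(v_0-u_0(x_0)\big)-\int_0^te^{-(t-s)/\tau}\,d\big(u_s(x_s)\big)=O(\tau^{1/2}+e^{-t/\tau}).
\]
Since $x_t=y_t-\tau v_t$, the next two claims follow from Taylor's formula. The last one holds because $\nabla u$ is a traceless $2\times2$ matrix with determinant $\det\Hess H$.
\end{proof}

By Lemma \ref{drift}, the measures \eqref{KB} are tight. The Krylov--Bogolyubov argument \cite[Sections 1.5 and 1.7]{Arn} shows that their limit points are steady states, so physical steady states exist. If we use \eqref{vbound} from time $-t$ and let $t\to\infty$, we see that every steady state is carried by $\{|v|\le2N_0\}$. By Oseledets' theorem, $D\Phi_{0,t}$ has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_4$ for $\P(d\omega)\mu_\omega(dz)$-almost every $(\omega,z)$. We can now state the main result.

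\begin{Theorem}\label{main}
Assume (H1) and (H2), and let $\nu>0$ be arbitrary. Then $0<\kappa<\infty$. For every $\eps>0$ and $q,R\ge1$ there is $\tau_0>0$ such that the following holds for all $\tau<\tau_0$ and every steady state $\mu$.
\begin{itemize}
\item[1.] We have $\big|\E\int Q(u_0,x)\,\rho_\omega(dx)-\kappa\tau\big|\le\eps\tau$ and, almost everywhere,
\[
|\lambda_1-\lambda|\le\eps,\qquad|\lambda_1+\lambda_2+\kappa\tau^2|\le\eps\tau^2.
\]
\item[2.] Almost surely, $\dim\rho_\omega\le2-(\kappa/\lambda-\eps)\,\tau^2$.
\item[3.] If $\mu$ is physical, there are a random measure $\rho'_\omega\le\rho_\omega$, with $\E\,\rho'_\omega(\T^2)\ge1-\tau^q$, and a finite constant $C_*$, depending on $\tau$ and $\mu_0$, such that almost surely
\[
\rho'_\omega(B(x,r))\le C_*\,r^{\,2-(\kappa/\lambda+\eps)\tau^2},\qquad x\in\T^2,\ r>0.
\]
In particular, $\dim\rho_\omega\ge2-(\kappa/\lambda+\eps)\,\tau^2$ with probability at least $1-\tau^q$.
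\end{itemize}
\end{Theorem}

\begin{Remark}{\em
Parts 2 and 3 give \eqref{intro-dim} for physical steady states. By part 1, the Kaplan--Yorke dimension $1+\lambda_1/|\lambda_2|$ has the same expansion. In terms of the Stokes number $\mathrm{St}=\lambda\tau$, the codimension is $(\kappa/\lambda^3)\,\mathrm{St}^2$ to leading order.

The first estimate in part 1 is Maxey's centrifuge effect, since $Q$ is positive where strain dominates rotation. Areas contract at rate $\tau Q$, and the bias in $Q$ is itself of order $\tau$. This explains the square.}
\end{Remark}

\section{The tracer process and the constant $\kappa$}\label{s3}

A tracer together with a unit tangent vector is a point $\zeta=(X,\theta)\in\T^2\times S^1$ that solves
\[
\dot\zeta=\Theta(u_t,\zeta),\qquad\Theta(u,X,\theta)=\big(u(X),\ (\theta^\perp\cdot\nabla u(X)\theta)\,\theta^\perp\big).
\]
Let $\cP_t$ be the Markov semigroup of $(u_t,\zeta_t)$. Let
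\[
V(u)=a_0\big(\|\operatorname{curl}u\|_{L^2}^2+a_1\|\operatorname{curl}u\|_{H^4}^{1/3}\big),
\]
where $a_0,a_1>0$ are suitable small constants. We use the following results of Cooperman and Rowan \cite{CR}.

\begin{Theorem}\label{CR}
Assume (H1).
\begin{itemize}
\item[(a)] There is $\delta_0<1$ such that $\E_u\,e^{\eta V(u_t)}\le Ce^{\delta_0\eta V(u)}$ for $t\ge1$ and $\eta\in(0,2)$. For all small $\eta>0$ and all $L>0$,
\[
\E_u\sup_{t\le1}\exp\Big(\eta V(u_t)+L\int_0^1\|\nabla u_s\|_\infty\,ds\Big)\le C_{L,\eta}\,e^{C\eta V(u)}.
\]
Moreover, $\E_u\|u_1\|_{H^6}$ is bounded on bounded subsets of $\cH$.
\item[(b)] For all $\eta,\gamma\in(0,1)$ and all Fr\'echet differentiable observables $f$,
\[
\|D\cP_1f\|\le e^{\eta V}\Big(C_{\eta,\gamma}\sqrt{\cP_1|f|^2}+\gamma\sqrt{\cP_1\|Df\|^2}\Big).
\]
\item[(c)] The semigroup $\cP_t$ has a unique stationary measure $\m$, whose marginal on $\cH\times\T^2$ is $\m_0\otimes dx$. The top Lyapunov exponent $\lambda$ of the tracer flow is positive.
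\end{itemize}
\end{Theorem}

By (c) and the Furstenberg--Khasminskii formula, $\lambda=\m(\theta\cdot\nabla u(X)\theta)$. We also use two classical facts about \eqref{NS}; see \cite[Chapter 2]{KS}. The solution depends continuously on the initial datum and on the path of $B$, and it tends to $0$ when $B\equiv0$. By the first fact, the support of an invariant measure is preserved when $B$ is replaced by any continuous path. By the second, the support of every $\cP_1$-invariant measure contains a point $(0,\zeta)$. Such a point is fixed when $B\equiv0$.

Let $\mathcal G$ be the class of $C^1$ functions $g(u,\zeta)$ such that $g$ and $Dg$ grow at most polynomially in $\|u\|_{\cH}$. The next lemma is a spectral gap of the type found in \cite{HM08}. We derive it from Theorem \ref{CR} for completeness.

\begin{Lemma}\label{gap}
For every $g\in\mathcal G$ and $\eta>0$ there are $C,c>0$ such that
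\[
|\cP_tg-\m(g)|+|\nabla_\zeta\cP_tg|\le Ce^{-ct}e^{\eta V},\qquad t\ge0.
\]
\end{Lemma}

\begin{proof}
We may take $\eta$ small. Put $|f|_\eta=\sup e^{-\eta V}|f|$, and let $\mathcal B$ be the space of $C^1$ functions with $|f|_\eta+|Df|_\eta<\infty$. We apply (b) with $(1-\delta_0)\eta$ in place of $\eta$ and with $\gamma$ small. Together with (a), this gives
\[
|\cP_nf|_\eta\le C|f|_\eta,\qquad|D\cP_nf|_\eta\le C|f|_\eta+2^{-n}|Df|_\eta.
\]
The image under $\cP_1$ of the unit ball of $\mathcal B$ is totally bounded for $|\cdot|_\eta$. Indeed, $e^{-\eta V}\cP_1f$ is uniformly small where $V$ is large. Elsewhere, $u_1$ lies in a compact set with high probability, and the Arzel\`a--Ascoli theorem applies. By Hennion's theorem \cite{Hen}, these two properties imply that the essential spectral radius of $\cP_1$ on $\mathcal B$ is at most $1/2$. As $\cP_1$ is power bounded, it remains to find the eigenvalues of modulus one.

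First, $\m$ is the only $\cP_1$-invariant probability measure. Since the functions $\cP_nf$ are equicontinuous, two ergodic measures with a common point in their supports coincide. If $\m'$ is ergodic, so is $\m'\cP_t$, and both supports contain the same point $(0,\zeta)$. Hence $\m'$ is stationary, and $\m'=\m$. It follows that $\frac1n\sum_{i<n}\cP_if\to\m(f)$ pointwise, for continuous $f$ with $|f|_\eta<\infty$.

Now let $\cP_1f=e^{ia}f$ with $f\ne0$. From $|f|\le\cP_1|f|$ we get $|f|\le\m(|f|)$, so $|f|$ is a positive constant on the support of $\m$. This forces $f(u_1,\zeta_1)=e^{ia}f(u_0,\zeta_0)$ a.s., for every starting point in the support. Starting from $(0,\zeta)$ and taking $B\equiv0$, we obtain $e^{ia}=1$, and then $f=\m(f)$. Thus $\cP_ng\to\m(g)$ exponentially fast in $\mathcal B$.

For other times, write $\cP_t=\cP_s\cP_n$ with $s<1$ and use the second bound in (a). That bound controls the derivative in $\zeta$ of the flow of $\Theta$, and it multiplies $\eta$ only by a fixed constant.
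\end{proof}

In particular, $\P$ is mixing under the shift. Since $Q\in\mathcal G$ and $\m(Q)=0$, we can define the corrector
\[
\psi:=\int_0^\infty\cP_tQ\,dt.
\]
It is continuous on $\cH\times\T^2$ and $C^1$ in $x$, and $|\psi|+|\nabla\psi|\le C_\eta e^{\eta V}$ for every $\eta>0$. By Lemma \ref{drift} and an integration by parts,
\begin{equation}\label{kappa}
\kappa=\m(Q\psi)=-\m\big(\nabla\psi\cdot(u\cdot\nabla u)\big).
\end{equation}

\begin{Lemma}\label{positive}
We have $0<\kappa<\infty$.
\end{Lemma}

\begin{proof}
For the stationary tracer, set
\[
\mathcal M=\psi(u_1,X_1)-\psi(u_0,X_0)+\int_0^1Q(u_t,X_t)\,dt.
\]
The shifts of $\mathcal M$ by integer times are martingale differences. The sum of the first $n$ of them differs from $\int_0^nQ(u_t,X_t)\,dt$ by a variable that is bounded in $L^2$. By Lemma \ref{gap}, this integral has variance $2\kappa n+O(1)$. Hence $2\kappa=\E\mathcal M^2$.

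Suppose that $\kappa=0$. Since $\mathcal M$ is a continuous function of $(u_0,X_0,B)$, it vanishes for every $u_0$ in the support of $\m_0$, every $X_0$ and every path $B$. By (H2), there are non-parallel $k,l\in\cZ$ with $|k|=|l|$. Consider the cellular flow
\[
U=\nabla^\perp H,\qquad H(x)=\cos(k\cdot x)+\cos(l\cdot x).
\]
It is a combination of the $\sigma_j$, and $b(aU)=-\nu|k|^2aU$ for $a\in\R$. Therefore one path $B$ drives $0$ to $U$, so that $U$ is in the support of $\m_0$, and another path keeps the fluid at $U$. Along the latter, a tracer placed at the center $x=0$ does not move. We get $\mathcal M=Q(U,0)=-2(k^\perp\cdot l)^2\ne0$, a contradiction.
\end{proof}

The last lemma of this section concerns paths that are close to tracers.

\begin{Lemma}\label{average}
Let $\zeta_t$ be an adapted, locally Lipschitz path with $\dot\zeta_t=\Theta(u_t,\zeta_t)+r_t$ and $r_t=O(\tau+e^{-t/\tau})$. For $g\in\mathcal G$ and $0\le s\le t$,
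\begin{equation}\label{duhamel}
\E\big(g(u_t,\zeta_t)\,|\,\cF_s\big)=\cP_{t-s}g(u_s,\zeta_s)+\int_s^t\E\big(\nabla_\zeta\cP_{t-s'}g(u_{s'},\zeta_{s'})\cdot r_{s'}\,|\,\cF_s\big)\,ds'.
\end{equation}
Moreover,
\begin{equation}\label{lln}
\int_0^tg(u_s,\zeta_s)\,ds=t\,\m(g)+O(\tau t),\qquad t\ge\tau^{-3}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\Psi_{s,t}$ be the flow of $\Theta(u_\cdot,\cdot)$. Along each realization,
\[
\frac{d}{ds'}\,g\big(u_t,\Psi_{s',t}(\zeta_{s'})\big)=\nabla_\zeta g\big(u_t,\Psi_{s',t}(\zeta_{s'})\big)\cdot D\Psi_{s',t}(\zeta_{s'})\,r_{s'}.
\]
We integrate over $[s,t]$ and condition on $\cF_{s'}$ under the integral. This gives \eqref{duhamel}.

Next, cut $[0,t]$ into $n\le\tau t$ intervals of length $1/\tau$ and a shorter remainder. The integral of $g-\m(g)$ over each interval is $O(1/\tau)$. By \eqref{duhamel} and Lemma \ref{gap}, its conditional expectation at the left endpoint is $O(1)$. Burkholder's inequality bounds the total by $O(n+\tau^{-1}\sqrt n+\tau^{-1})$, which is $O(\tau t)$ for $t\ge\tau^{-3}$.
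\end{proof}

The same statements hold for paths $y_t$ in $\T^2$ and functions $g(u,y)$. Such functions of class $\mathcal G$ are dense in $L^1(\m_0;C(\T^2))$, and $u_s$ has law $\m_0$. Hence, as $\tau\to0$ and uniformly over such paths,
\begin{equation}\label{L1}
\frac1t\int_0^t\E\,g(u_s,y_s)\,ds=\m(g)+o(1),\qquad t\ge\tau^{-3},\quad g\in L^1(\m_0;C(\T^2)).
\end{equation}

\section{Cone estimates for the linearized flow}\label{s4}

We set $T:=\tau^{-7}$ and $\bar N:=\tau^{-1/10}$. The linearization of \eqref{yw} is
\begin{equation}\label{lin}
\dot Y=A_t(Y-W),\qquad\dot W=A_t(Y-W)-W/\tau,
\end{equation}
with $A_t=\nabla u_t(x_t)$. The difference of two solutions of \eqref{yw}, lifted to $\R^4$, also solves \eqref{lin}, with $A_t$ equal to an average of $\nabla u_t$ along a segment. In this section $A_t$ is any measurable family of matrices with $|A_t|\le\bar N$. We introduce the cones
\[
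\cC:=\{|W|\le|Y|/2\},\qquad\cC':=\{|W|\le|Y|/4\}.
\]

\begin{Lemma}\label{cone}
Both cones are forward invariant under \eqref{lin}. Solutions in $\cC$ satisfy
\begin{equation}\label{slow}
\Big|\frac d{dt}\log|Y_t|\Big|\le2|A_t|,\qquad\frac{|W_t|}{|Y_t|}\le e^{-t/\tau}\frac{|W_0|}{|Y_0|}+3\int_0^te^{-(t-s)/\tau}|A_s|\,ds.
\end{equation}
If a solution is outside $\cC'$ at time $t_1$, then for $0\le t\le t_1$
\begin{equation}\label{fast}
|W_t|\le e^{-t/2\tau}|W_0|,\qquad|Y_t-Y_{t_1}|+|W_t-e^{-t/\tau}W_0|\le20\,\tau\bar Ne^{-t/2\tau}|W_0|.
\end{equation}
\end{Lemma}

\begin{proof}
The ratio $\varrho=|W|/|Y|$ satisfies $\dot\varrho\le(1+\varrho)^2|A_t|-\varrho/\tau$. Since $\tau\bar N$ is small, this gives the invariance and \eqref{slow}. A solution outside $\cC'$ at time $t_1$ is outside $\cC'$ on all of $[0,t_1]$, so $|Y-W|\le5|W|$ there. Hence $\frac d{dt}|W|\le-|W|/2\tau$, and \eqref{fast} follows by integrating \eqref{lin}.
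\end{proof}

We write $s_1\ge s_2\ge\dots$ for the singular values of a linear map. A \emph{plane} is a two-dimensional linear subspace of $\R^4$.

\begin{Lemma}\label{sing}
Let $M$ be the solution matrix of \eqref{lin} on $[0,T]$, and let $P\subset\cC$ be a plane. Then
\[
s_i(M|_P)\le s_i(M)\le Cs_i(M|_P)\quad(i=1,2),\qquad s_3(M)\le e^{-T/2\tau}.
\]
For $c\in\cC$ we have $|Mc|\ge e^{-T/4\tau}|c|$ and $|Mc|\ge C^{-1}s_2(M)|c|$. For every $c\in\R^4$,
\[
\dist(Mc,MP)\le Ce^{-T/2\tau}\dist(c,P).
\]
\end{Lemma}

\begin{proof}
Let $P_f$ be the plane of initial data for which $Y_T=0$. By \eqref{fast}, $P_f\subset\{|Y|\le|W|\}$ and $\|M|_{P_f}\|\le e^{-T/2\tau}$. This gives the bound on $s_3$. It also shows that the projections of the splitting $\R^4=P\oplus P_f$ are bounded by an absolute constant, and the last inequality follows. By \eqref{slow}, $|Mc|\ge\frac12e^{-2\bar NT}|c|\ge e^{-T/4\tau}|c|$ for $c\in\cC$. Therefore
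\[
s_i(M)\le Cs_i(M|_P)+Ce^{-T/2\tau}\le C's_i(M|_P),\qquad i=1,2.
\]
Finally, every $c\in\cC$ belongs to a plane contained in $\cC$, whence $|Mc|\ge C^{-1}s_2(M)|c|$.
\end{proof}

\section{Block representation of the flow}\label{s5}

Block $j\in\Z$ is the time interval $[(j-1)T,jT]$, and $F_j$ is the flow of \eqref{yw} across it. For a large constant $C_1$, define the integers
\[
\Lambda_j:=\Big\lceil C_1\int_{(j-1)T}^{jT}\max(N_t,1/\tau)\,dt\Big\rceil,\qquad\bar\Lambda:=\lceil C_1T/\tau\rceil.
\]
By Gronwall's lemma, $DF_j$, $DF_j^{-1}$ and $D^2F_j$ are bounded by $e^{\Lambda_j}$ on all of $\cX$. We say that block $j$ is \emph{calm} if $N_t\le\bar N$ throughout it; in that case $\Lambda_j=\bar\Lambda$. The moment bounds on $N$ give, for every $q$,
\begin{equation}\label{calm}
\E\big[\Lambda_j^2\,\ind_{\{j\text{ is not calm}\}}\big]\le C_q\tau^q.
\end{equation}

A \emph{state} is a triple $(z,e,P)$, made of a point of $\cX$, a plane $P$ and a unit vector $e\in P$. It is \emph{admissible} at time $t$ if it is $\cF_t$-measurable and $|v|\le2N_t$. The flow and its derivative carry admissible states to admissible states. The next proposition contains all the probabilistic estimates that we need. We postpone its proof to Section \ref{s8}.

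\begin{Proposition}\label{block}
Let $(z,e,P)$ be admissible at time $0$, and let $M=DF_1(z)$. The following holds as $\tau\to0$, uniformly in the state and for every $q$.
\begin{itemize}
\item[1.] We have
\[
\frac1T\,\E\int_0^TQ(u_t,x_t)\,dt=\kappa\tau+o(\tau),\qquad\frac1T\,\E\log\big(s_1(M)s_2(M)\big)=-\kappa\tau^2+o(\tau^2).
\]
\item[2.] If $P\subset\cC'$, then, with probability at least $1-C_q\tau^q$,
\begin{equation}\label{growth}
|\log s_1(M)-\lambda T|+|\log s_2(M)+\lambda T|\le\tau^{1/2}T,\qquad\log|Me|\ge\log s_1(M)-\tau^3T.
\end{equation}
\item[3.] For arbitrary $P$, we have $\P(MP\not\subset\cC')\le C_q\tau^q$.
\end{itemize}
\end{Proposition}

We now release a particle in an admissible state at a time $-s$, with $(n-1)T<s\le nT$, and observe it at time $0$. It crosses the blocks $j=-n+1,\dots,0$, the first of which we shorten so that it begins at $-s$. Let $(z_j,e_j,P_j)$ be the state at the end of block $j$, with $j=-n$ standing for the release. We put
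\[
M_j=DF_j(z_{j-1}),\qquad\alpha_j=\log|M_je_{j-1}|,\qquad\beta_j=\log s_1(M_j),\qquad D_j=\log\big(s_1(M_j)s_2(M_j)\big).
\]
Block $j$ is \emph{regular} for this particle if it is calm, if $P_{j-1}$ and $P_j$ are contained in $\cC'$, and if \eqref{growth} holds for $M_j$ and $e_{j-1}$. The first block always counts as irregular. On any block, $|\alpha_j|$, $|\beta_j|$ and $|D_j|/2$ are at most $\Lambda_j$.

\begin{Lemma}\label{typical}
Let $\eps>0$, and let $\tau$ be small, depending on $\eps$. For every $\delta>0$ there is $K\ge\bar\Lambda$, independent of $s$ and of the initial state, such that with probability at least $1-\delta$ the following holds for all $0\le k\le n$:
\begin{equation}\label{T}
\sum_{\substack{-k<j\le0\\ j\text{ irregular}}}\Lambda_j^2\le k+K,\qquad\quad\Big|\sum_{-k<j\le0}D_j+\kappa\tau^2Tk\Big|\le\eps\tau^2Tk+K.
\end{equation}
Moreover, if $n\ge3$, block $0$ is regular with probability at least $1-C_q\tau^q$, for every $q$.
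\end{Lemma}

\begin{proof}
Let $Z$ be a function of the state at time $0$ and of the fluid up to time $T$, with $|Z|\le2\Lambda_1^2$. Suppose that $\E Z\le a$ for all admissible states. Let $\bar Z$ be the essential supremum of $\E(Z|\cF_0)$ over these states. Two admissible states can be pasted along an event in $\cF_0$, so the family is directed upwards, and $\E\bar Z\le a$. The corresponding variable $Z_j$ of block $j$ satisfies
\[
\E\big(Z_j\,|\,\cF_{(j-1)T}\big)\le\bar Z\circ\vartheta_{(j-1)T}.
\]
Fix $\eta>0$. By the ergodic theorem, the sums of the right-hand side over $-k<j\le0$ are at most $(a+\eta)k+K$ for all $k$, with probability tending to one as $K\to\infty$. The differences $Z_j-\E(Z_j|\cF_{(j-1)T})$ are bounded in $L^4$. By Burkholder's inequality, the probability that one of their sums exceeds $\eta k+K$ is at most $C_\tau\sum_kk^2(\eta k+K)^{-4}$, which tends to zero as $K\to\infty$. The shortened block contributes at most $2\Lambda_{-n+1}^2$, whose law does not depend on $n$. Hence
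\[
\sum_{-k<j\le0}Z_j\le(a+2\eta)k+3K\qquad\text{for all }k\le n,
\]
with probability tending to one as $K\to\infty$, uniformly in $s$ and in the initial state.

The choices $Z_j=\pm D_j$ and part 1 of Proposition \ref{block} give the second bound in \eqref{T}. For the first bound, let $Z_j=\Lambda_j^2$ in each of the following cases, and $Z_j=0$ otherwise: block $j$ is the first one; it is not calm; $P_j\not\subset\cC'$; or $P_{j-1}\subset\cC'$ and \eqref{growth} fails. By \eqref{calm} and parts 2 and 3 of Proposition \ref{block}, $\E Z_j\le C_q\tau^q$ for all blocks but the first. If $j$ is irregular, then either $Z_j=\Lambda_j^2$, or $j$ is calm and $Z_{j-1}\ge\bar\Lambda^2=\Lambda_j^2$. This gives the first bound, after enlarging $K$, and also the last statement.
\end{proof}

A particle that satisfies \eqref{T} for all $k\le n$ is called \emph{typical}. For such a particle,
\begin{equation}\label{tempered}
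\Lambda_j\le k+K,\qquad-k<j\le0.
\end{equation}
Since $\tau^2T=\tau^{-5}$, a loss of a constant factor per block will always be negligible.

\begin{proof}[Proof of Theorem \ref{main}, part 1]
A sample from $\mu_{\vartheta_{-nT}\omega}$ can be written as a function of the past of the fluid and of an independent uniform variable. For each value of that variable we get an admissible state, with $P=\{W=0\}$ and a fixed $e\in P$. So Proposition \ref{block} and Lemma \ref{typical} apply to a steady state. The estimate for $Q$ follows at once, by stationarity.

Let $M=M_0\cdots M_{-n+1}$. Then
\[
\sum_j\alpha_j\le\log s_1(M)\le\sum_j\beta_j,\qquad\sum_j\log(s_1s_2)\big(M_j|_{P_{j-1}}\big)\le\log(s_1s_2)(M)\le\sum_jD_j.
\]
By Lemma \ref{sing}, on a regular block $\log(s_1s_2)(M_j|_{P_{j-1}})\ge D_j-C$. Thus, for a typical particle,
\[
|\log s_1(M)-\lambda Tn|\le2\tau^{1/2}Tn+C(n+K),\qquad|\log(s_1s_2)(M)+\kappa\tau^2Tn|\le\eps\tau^2Tn+C(n+K).
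\]
By stationarity, $M$ has the law of $D\Phi_{0,nT}$. We divide by $nT$, let $n\to\infty$, and then let $\delta\to0$.
\end{proof}

\section{Covering the cluster: the upper bound}\label{s6}

For each $r\in(0,1)$ we fix a partition of $\cX$ into cubes with diameter between $r/2$ and $r$. We call them \emph{cells of size} $r$.

\begin{proof}[Proof of Theorem \ref{main}, part 2]
Release the particles at time $-nT$ with distribution $\mu_{\vartheta_{-nT}\omega}$. Let $G_n(\omega)\subset\cX$ be the set of final points of the typical ones, so that $\E\mu_\omega(G_n)\ge1-\delta$. Put
\[
a=(\lambda+\eps)T,\qquad r_j=e^{-2(n+K)-a(j+n)},\qquad-n\le j\le0.
\]
For a cell $\mathsf c$ of size $r_{j-1}$, let $\mathsf n_j(\mathsf c)$ be the number of cells of size $r_j$ that meet $F_j(\mathsf c)$.

Suppose that $\mathsf c$ contains the point $z_{j-1}$ of a typical particle. By \eqref{tempered}, $e^{\Lambda_j}r_{j-1}^2\le r_j$. So $F_j(\mathsf c)$ lies within distance $r_j$ of an ellipsoid with semi-axes $r_{j-1}s_i(M_j)$, and
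\[
\log\mathsf n_j(\mathsf c)\le C+\sum_{i=1}^4\log^+\big(e^as_i(M_j)\big).
\]
On a regular block, $s_2(M_j)\ge e^{-a}\ge s_3(M_j)$ by \eqref{growth} and Lemma \ref{sing}, and the right-hand side equals $C+D_j+2a$. On an irregular block it is at most $D_j+2a+C\Lambda_j$. By \eqref{T}, the product of the numbers $\mathsf n_j$ along the sequence of cells visited by a typical particle is at most
\[
\mathcal N:=\exp\big((2a-(\kappa-\eps)\tau^2T)\,n+C(n+K)\big).
\]

At most $\mathcal N$ such sequences start from a given cell. Indeed, a random walk that chooses each next cell uniformly gives each of them probability at least $1/\mathcal N$. The number of possible initial cells is at most $e^{C(n+K)}$, because $|w_{-n}|\le\Lambda_{-n+1}\le n+K$. Hence $G_n$ is covered by $\mathcal Ne^{C(n+K)}$ cells of diameter at most $e^{-an}$. Summing over $n$, we find that $G:=\limsup_nG_n$ satisfies
\[
\dim_{\mathrm H}G\le2-\frac{(\kappa-\eps)\tau^2T-C}{(\lambda+\eps)T}.
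\]
By Fatou's lemma, $\E\mu_\omega(G)\ge1-\delta$. The bound on the dimension does not depend on $\delta$, so we may take a union along a sequence $\delta\to0$. The projection $z\mapsto x=y-w$ is Lipschitz, and $\eps$ is arbitrary. This proves the claim.
\end{proof}

\section{The flow on a curve: the lower bound}\label{s7}

Fix $\omega$, a release time $-s$, a coordinate $x_2$ and a velocity $|v|\le R$. We release the circle of particles with positions $(\xi,x_2)$, where $\xi\in\R/2\pi\Z$, and with velocity $v$. They all carry $P=\{W=0\}$ and $e=((1,0),0)$. We lift $z_j(\xi)$ to a curve in $\R^4$, write $x_0(\xi)$ for the final position, and set
\[
t_j=\partial_\xi z_j\in P_j,\qquad L_j=|t_j|.
\]
Thus $L_{-n}=1$ and $\alpha_j=\log(L_j/L_{j-1})$. We call $\xi$ \emph{good} if the particle is typical and block $0$ is regular. For good $\xi$ and $l\le j\le0$, \eqref{growth} and \eqref{T} give
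\begin{equation}\label{sums}
\sum_{l<i\le j}(\beta_i-\alpha_i)\le\tau^3T(j-l)+2(|l|+K),\qquad\sum_{l<i\le j}\alpha_i\ge\tfrac12\lambda T(j-l)-2(|l|+K).
\end{equation}

\subsection{Linearization along the curve}

\begin{Lemma}\label{curve}
Let $\xi$ be good, let $-n\le i\le0$, and put $c_j=z_j(\xi+d)-z_j(\xi)$. If
\[
\eta_i:=e^{8(|i|+K)}\,|d|\,L_i(\xi)\le1/2,
\]
then $|c_j-d\,t_j(\xi)|\le\eta_i\,|d|\,L_j(\xi)$ for all $j\le i$.
\end{Lemma}

\begin{proof}
We argue by induction on $j$. The initial curve is affine, so
\[
c_j-d\,t_j=\sum_{-n<l\le j}M_j\cdots M_{l+1}\,\mathcal R_l,\qquad|\mathcal R_l|\le e^{\Lambda_l}|c_{l-1}|^2\le4e^{3\Lambda_l}d^2L_l^2,
\]
where we used the induction hypothesis. By \eqref{sums},
\[
\|M_j\cdots M_{l+1}\|\le\frac{L_j}{L_l}\,e^{\tau^3T(i-l)+2(|l|+K)},\qquad L_l\le L_i\,e^{-\lambda T(i-l)/2+2(|l|+K)}.
\]
Also $\Lambda_l\le|l|+1+K$ and $|l|=|i|+(i-l)$. Hence the term of index $l$ is at most
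\[
4\,d^2L_iL_j\exp\big(7(|i|+K)+3-(\tfrac12\lambda T-\tau^3T-7)(i-l)\big).
\]
Since $T$ and $K$ are large, the sum over $l$ is at most $\eta_i|d|L_j$.
\end{proof}

\subsection{Separating the streams}

We now show that a small amount of information keeps the difference of two particles in the cone $\cC$, even across caustics. Fix $k<n$. Let $I$ be the set of irregular blocks in $(-k,0]$ for some good $\xi$. Define integers $h_j$ backwards in time, by $h_0=0$ and
\[
h_{j-1}=h_j+3\Lambda_j\quad\text{if }j\in I,\qquad h_{j-1}=(h_j-1)^+\quad\text{if }j\notin I.
\]
The number $e^{-h_j}$ is the angular precision needed at time $jT$ to cross the irregular blocks that follow. Let
\[
J=I\cup\{j\in(-k,0]:h_j>0\},\qquad\delta_j=e^{-h_j-3\Lambda_j}.
\]
The \emph{label} of a particle is the list, for $j\in J$, of the cells of size $\delta_j$ that contain $z_{j-1}$. The difference of two points of $\cX$ has several lifts to $\R^4$, which differ only in $Y$. If the shortest lift is in $\cC$, then all of them are.

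\begin{Lemma}\label{labels}
Fix $k$ and $I$ as above.
\begin{itemize}
\item[1.] The particles of the circle have at most $e^{C(k+K)}$ different labels.
\item[2.] Let $\xi$ be good, with irregular set $I$ in $(-k,0]$. Suppose that $\xi+d$ has the same label and that $|d|L_{-k}(\xi)\le e^{-12(k+K)}$. Then all lifts of $z_j(\xi+d)-z_j(\xi)$ are in $\cC$ for $j=0$, and for every $j\in[-k,0)$ with $j+1\notin I$.
\end{itemize}
\end{Lemma}

\begin{proof}
1. At each $j\in J\setminus I$ we have $\Lambda_j=\bar\Lambda$ and $h_{j-1}=h_j-1$. Hence $|J\setminus I|\le3\sum_{I}\Lambda_j$, and \eqref{T} gives
\[
\sum_{j\in J}\Lambda_j\le4\sum_{j\in I}\Lambda_j^2\le4(k+K),\qquad h_j\le3(k+K).
\]
We choose the entries of the label in increasing order of $j$. If $j-1\in J$, the previous entry confines $z_{j-1}$ to a set of diameter at most $e^{-h_{j-1}}\le e^{1-h_j}$. This leaves at most $Ce^{12\Lambda_j}$ choices. If $j-1\notin J$, we use $|w_{j-1}|\le\Lambda_j$ and get at most $C\Lambda_j^2e^{4h_j+12\Lambda_j}$ choices. In this case $h_j\le1$, except possibly for $j=-k+1$. Multiplying these bounds proves the claim.

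2. We may assume $d\ne0$. Let $c_j$ be the shortest lift, and put $\phi_j=\dist(c_j,P_j)/|c_j|$. We prove by induction on $j$ that
\begin{equation}\label{ind}
\text{either}\quad\phi_j\le\tfrac1{10}e^{-h_j},\qquad\text{or}\quad h_j=0\ \text{ and }\ c_j\in\cC.
\end{equation}
This is enough. Indeed, $P_j\subset\cC'$ for the indices in the statement, and then $\phi_j\le\frac1{10}$ implies $c_j\in\cC$.

For $j=-k$, Lemma \ref{curve} gives $\phi_{-k}\le2e^{-4(k+K)}$, so \eqref{ind} holds. Assume \eqref{ind} at time $j-1$. There are three cases.

If $j\notin J$, the block is regular, $h_j=0$, and all lifts are in $\cC$ at time $j-1$. By Lemma \ref{cone}, applied to differences of solutions, they are in $\cC$ at time $j$.

In the other two cases the labels give $|c_{j-1}|\le\delta_j$. The image of $c_{j-1}$ is then short, so it equals $c_j$. Consequently,
\[
|c_j-M_jc_{j-1}|\le e^{\Lambda_j}\delta_j|c_{j-1}|,\qquad|c_j|\ge e^{-\Lambda_j}|c_{j-1}|.
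\]
If $j\in I$, then $\phi_{j-1}\le\delta_j$, and so $\phi_j\le e^{2\Lambda_j}(\phi_{j-1}+\delta_j)\le\frac1{10}e^{-h_j}$.

If $j\in J\setminus I$, then $c_{j-1}\in\cC$ and $\phi_{j-1}\le e^{1-h_j}$. Lemma \ref{sing}, applied to the difference of the two solutions, gives $|c_j|\ge e^{-T/4\tau}|c_{j-1}|$. Applying the last inequality of that lemma to $M_j$, we get
\[
\phi_j\le Ce^{-T/4\tau}\phi_{j-1}+e^{2\Lambda_j}\delta_j\le\tfrac1{10}e^{-h_j}.\qedhere
\]
\end{proof}

\subsection{The mass of a ball}

\begin{Proposition}\label{ball}
Let $\eps\in(0,\lambda)$, let $\tau$ be small, and put $\Delta=2-(\kappa+2\eps)\tau^2/(\lambda-\eps)$. For every ball $B\subset\T^2$ of radius $r\in[e^{-n},e^{-20K}]$, the set of good $\xi$ with $x_0(\xi)\in B$ has Lebesgue measure at most $e^{CK}r^\Delta$.
\end{Proposition}

\begin{proof}
\emph{Step 1. Choice of the time window.} For good $\xi$, put $\gamma_j=C_0-\log s_2(M_j)$ on regular blocks and $\gamma_j=\Lambda_j$ on irregular ones. Here $C_0$ is a large constant. Then $(\lambda-\eps)T\le\gamma_j\le\Lambda_j$. Let $k=k(\xi)\ge0$ be the largest integer such that
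\begin{equation}\label{window}
r\exp\Big(\sum_{-k<j\le0}\gamma_j\Big)\le e^{-20(k+K)}.
\end{equation}
We have
\begin{equation}\label{kmax}
k\le\frac{\log(1/r)}{(\lambda-\eps)T}<n.
\end{equation}
By maximality and \eqref{tempered}, the sum in \eqref{window} is at least $\log(1/r)-C(k+K)$. Moreover, $\alpha_j\ge\gamma_j+D_j-\tau^3T-C_0$ on regular blocks, and $\alpha_j\ge\gamma_j+D_j-4\Lambda_j$ on irregular ones. Thus \eqref{T} gives
\begin{equation}\label{stretch}
L_{-k}/L_0\le r\exp\big((\kappa+\eps+\tau)\tau^2Tk+C(k+K)\big).
\end{equation}

We divide the good points into classes according to $k$, the set $I$ and the label. By Lemma \ref{labels}, there are at most $2^ke^{C(k+K)}$ classes for each $k$. Let $S$ be the set of points of one class for which $x_0\in B$. For $\xi\in S$, let $\mathcal U(\xi)$ be the interval with center $\xi$ and radius $e^{-12(k+K)}/L_{-k}(\xi)$. By \eqref{sums}, $L_{-k}\ge e^{-2(k+K)}$, so this radius is less than one.

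\smallskip\noindent\emph{Step 2. If $\xi\in S$ and $\xi+d\in S\cap\mathcal U(\xi)$, then $|d|L_0(\xi)\le10r$.} Let $\hat c_0=(Y,W)$ be a lift of $z_0(\xi+d)-z_0(\xi)$ with $|Y-W|\le2r$. By Lemma \ref{labels}, $\hat c_0\in\cC$, so $|\hat c_0|\le5r$. Let $\hat c_j$ be the lifts obtained by following the two particles backwards. We claim that
\[
|\hat c_j|\le5r\exp\Big(\sum_{j<i\le0}\gamma_i\Big)\le5e^{-20(k+K)},\qquad-k\le j\le0.
\]
Assume this at time $j$. We always have $|\hat c_{j-1}|\le e^{\Lambda_j}|\hat c_j|$, which settles the irregular blocks. It also shows that $|\hat c_{j-1}|\le5e^{-19(k+K)}$. On a regular block $\hat c_{j-1}\in\cC$, and Lemma \ref{sing} gives
\[
|\hat c_j|\ge C^{-1}s_2(M_j)|\hat c_{j-1}|-e^{\Lambda_j}|\hat c_{j-1}|^2\ge e^{-\gamma_j}|\hat c_{j-1}|.
\]
This proves the claim.

Let $c_j$ be as in Lemma \ref{curve}. Since $\xi+d\in\mathcal U(\xi)$, we have $\eta_{-k}\le1/2$. Both $c_{-k}$ and $\hat c_{-k}$ have length less than one, so they coincide, and $c_j=\hat c_j$ for all $j\ge-k$. If $\eta_j\le1/2$ for some $j\in[-k,0)$, then $|d|L_j\le2|c_j|\le10e^{-20(k+K)}$. Hence $|d|L_{j+1}\le10e^{-19(k+K)}$, and $\eta_{j+1}\le1/2$. By induction $\eta_0\le1/2$, and therefore $|d|L_0\le2|c_0|\le10r$.

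\smallskip\noindent\emph{Step 3. Conclusion.} By Step 2 and \eqref{stretch}, the proportion of $\mathcal U(\xi)$ occupied by $S$ is at most
\[
10\,r\,e^{12(k+K)}L_{-k}/L_0\le r^2\exp\big((\kappa+\eps+\tau)\tau^2Tk+C(k+K)\big).
\]
Every compact subset of $S$ is covered by finitely many of these intervals, with overlap at most two. So the same bound, multiplied by $4\pi$, holds for the measure of $S$. We sum over the classes and over the values of $k$ allowed by \eqref{kmax}. Since $\tau^3T+C\le\eps\tau^2T$ for small $\tau$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
Use Lemma \ref{typical} with $\delta=\tau^q/2$. Let $\tilde\mu^s_\omega$ be the image under $\Phi^\omega_{-s,0}$ of the restriction of $\mu_0$ to the good points. For $s>2T$ and small $\tau$, its expected mass is at least $1-\tau^q$. We integrate Proposition \ref{ball} over $x_2$ and $v$, using that $f_0$ is bounded. This gives a constant $C_*$, independent of $s$ and $\omega$, such that
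\[
\tilde\mu^s_\omega\big(x\in B(x',r)\big)\le C_*r^\Delta,\qquad x'\in\T^2,\quad r\ge e^{-s/T}.
\]

Replace $(\Phi^\omega_{-s,0})_*\mu_0$ by $\tilde\mu^s_\omega$ in \eqref{KB}. Along a subsequence of the sequence that defines $\mu$, these smaller measures converge to some $\P(d\omega)\mu'_\omega(dz)$. It satisfies $\mu'_\omega\le\mu_\omega$ and has mass at least $1-\tau^q$. The bound on balls passes to the limit for every $r>0$: it suffices to test with products of a non-negative bounded continuous function of $\omega$ and a continuous function of $x$. Let $\rho'_\omega$ be the marginal of $\mu'_\omega$.

The measure $\rho'_\omega$ gives no mass to sets of dimension less than $\Delta$. Therefore $\dim\rho_\omega\ge\Delta$ whenever $\rho'_\omega\ne0$, and this has probability at least $1-\tau^q$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{block}}\label{s8}

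Let $A_t=\nabla u_t(x_t)$. By \eqref{NS},
\begin{equation}\label{dA}
dA_t=\Gamma_t\,dt+\sum_k\nabla\sigma_k(x_t)\,dB^k_t,\qquad|\Gamma_t|\le CN_t^2,\qquad\nabla\sigma_k=\pm c_k\,e_{-k}\,k^\perp\otimes k.
\end{equation}
For parts 1 and 2 we replace $A_t$ in \eqref{lin} by $\tilde A_t=A_t\ind_{\{N_t\le\bar N\}}$. This changes nothing on a calm block, and $A_t-\tilde A_t=O(\tau^q)$ for every $q$.

By Lemma \ref{cone}, a plane $P\subset\cC$ evolves as a graph $W=\tau S_tY$. The matrix $S_t$ is adapted, and
\begin{equation}\label{ric}
\tau\dot S=(I-\tau S)\tilde A(I-\tau S)-S,\qquad|S_t|\le e^{-t/\tau}|S_0|+6N_t.
\end{equation}
On this plane the component $Y$ evolves by the $2\times2$ matrix $\bY_t$, where
\[
\dot\bY=\tilde A(I-\tau S)\bY,\qquad\bY_0=I.
\]
Since $\tr\tilde A=0$,
\begin{equation}\label{det}
\log\det\bY_t=-\tau\int_0^t\tr(\tilde A_sS_s)\,ds.
\end{equation}
On a calm block, Lemma \ref{sing} shows that $s_i(M)$ and $s_i(\bY_T)$ agree up to a constant factor, for $i=1,2$.

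\subsection{Contraction of areas}

We prove part 1. Write $\langle f\rangle=\frac1T\int_0^T\E f_t\,dt$.

\smallskip\noindent\emph{Step 1. The mean of $Q$.} We apply \eqref{duhamel} to $g=Q$ and to the path $y_t$, for which $r_t=u_t(x_t)-u_t(y_t)=O(\tau)$. Integrating over $t\in[0,T]$ and using Lemma \ref{gap}, we get
\[
\langle Q(u,y)\rangle=\langle\nabla\psi(u,y)\cdot r\rangle+O(1/T).
\]
By \eqref{ydrift}, \eqref{L1} and \eqref{kappa},
\[
\langle Q(u,y)\rangle=-\tau\big\langle(\nabla\psi\cdot(u\cdot\nabla u))(y)\big\rangle+O(\tau^{3/2})=\kappa\tau+o(\tau).
\]
Next, by Taylor's formula and Lemma \ref{drift},
\[
\langle Q(u,x)\rangle=\langle Q(u,y)\rangle-\tau\langle(u\cdot\nabla Q)(y)\rangle+O(\tau^{3/2}).
\]
As $\div u=0$, we have $\m(u\cdot\nabla Q)=0$. By \eqref{L1} again, $\langle Q(u,x)\rangle=\kappa\tau+o(\tau)$.

\smallskip\noindent\emph{Step 2. The Riccati equation.} Take $S_0=0$. Then \eqref{ric} reads
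\[
\tau\dot S=A-S-\tau(SA+AS)+O(\tau^2).
\]
By \eqref{dA} and variation of constants, $S_t-A_t=O(\tau^{1/2}+e^{-t/\tau})$. It\^o's formula for $\tau\tr(AS)$ gives
\begin{align*}
\langle\tr(AS)\rangle&=\langle\tr A^2\rangle+\tau\big\langle\tr(\Gamma S)-2\tr(A^2S)\big\rangle+O(\tau^2)\\
&=\langle\tr A^2\rangle+\tau\big\langle\tr(\Gamma A)-2\tr A^3\big\rangle+O(\tau^{3/2}).
\end{align*}
We have $\tr A^3=0$, because $A$ is a traceless $2\times2$ matrix. Each $\nabla\sigma_k$ is nilpotent, so It\^o's formula for $\tr A^2$ has no second-order term. It gives $\langle\tr(\Gamma A)\rangle=O(1/T)$. Since $\tr A^2=Q(u,x)$, Step 1 and \eqref{det} yield
\[
\E\log\det\bY_T=-\tau T\big(\kappa\tau+o(\tau)\big).
\]
On a calm block, $\log(s_1s_2)(M)$ and $\log\det\bY_T$ differ by a bounded amount. The other blocks contribute $o(1)$ to both expectations, by \eqref{calm}. This proves part 1.

\subsection{Growth of vectors}

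We prove part 2. Now $|\tau S_0|\le1/4$, and \eqref{ric} gives
\[
\tilde A_t(I-\tau S_t)=\nabla u_t(y_t)+O(\tau+e^{-t/\tau}).
\]
Let $Y_t=\bY_tY_0$, where $Y_0$ is an $\cF_0$-measurable unit vector. The path $(y_t,Y_t/|Y_t|)$ satisfies the hypothesis of Lemma \ref{average}. Taking $g=\theta\cdot\nabla u(y)\theta$ in \eqref{lln}, and using \eqref{det}, we get
\begin{equation}\label{Y}
\log|Y_t|=\lambda t+O(\tau t),\qquad\log\det\bY_t=O(\tau t),\qquad t\ge\tau^{-3}.
\end{equation}

Choose $Y_0$ parallel to the $Y$-component of $e$, and let $Y'_t=\bY_tY_0^\perp$. The sine of the angle between $Y_t$ and $Y_t'$ is
\[
\phi_t=\frac{\det\bY_t}{|Y_t|\,|Y'_t|}.
\]
By \eqref{Y} and Markov's inequality, $\P(\phi_t>e^{-\lambda t})\le C_q\tau^q$ for $t\ge\tau^{-3}$ and every $q$. Hence $\phi_t=O(\tau^4)$ for these times. The two vectors solve the same linear equation, so
\[
\Big|\log\frac{|Y_T|}{|Y'_T|}\Big|\le C\int_0^TN_t\,\phi_t\,dt=O(\tau^{-3}+\tau^4T)=O(\tau^4T).
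\]
Since $|Y_T|\le s_1(\bY_T)\le|Y_T|+|Y'_T|$, it follows that
\[
\log s_1(\bY_T)-\log|Y_T|=O(\tau^4T),\quad\log s_1(\bY_T)=\lambda T+O(\tau T),\quad\log s_2(\bY_T)=-\lambda T+O(\tau T).
\]
On a calm block, $|Me|$ and $|Y_T|$ agree up to a constant factor. Markov's inequality and \eqref{calm} now give part 2.

\subsection{Return to the cone}

We prove part 3. Let $P_t$ be the image of $P$ at time $t$, under the true linearized flow. Consider the events
\[
E_i=\Big\{\sup_{[0,i]}N_t\le\bar N,\ P_i\not\subset\cC'\Big\},\qquad i=0,1,2,\dots
\]
By Lemma \ref{cone}, they decrease with $i$. We show that $\P(E_{i+1}|\cF_i)\le1/2$ for small $\tau$. This gives $\P(E_{\lfloor T\rfloor})\le2^{-\lfloor T\rfloor}$, and part 3 follows from \eqref{calm}. By a time shift we may take $i=0$. In the rest of the proof, $O(\cdot)$ denotes a deterministic bound that holds on $E_1$.

\smallskip\noindent\emph{Step 1.} On $E_1$, some solution of \eqref{lin} starts in $P$ and is outside $\cC'$ at time $1$. We normalize it by $|W_0|=1$. By \eqref{fast}, $|Y_1|\le4e^{-1/2\tau}$ and
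\[
Y_t-W_t=-e^{-t/\tau}W_0+O\big(\tau\bar Ne^{-t/2\tau}+e^{-1/2\tau}\big).
\]
Moreover, \eqref{NS} and $|x_t-x_0|\le2\bar Nt$ give
\[
A_t=A_0+\sum_k\nabla\sigma_k(x_0)\,(B^k_t-B^k_0)+O(\bar N^2t).
\]
We insert both expansions into $Y_0=Y_1-\int_0^1A_t(Y_t-W_t)\,dt$ and obtain
\begin{equation}\label{G}
\tau^{-3/2}(Y_0-\tau A_0W_0)=GW_0+O(\tau^{3/10}),
\end{equation}
where
\[
G:=\sum_k\nabla\sigma_k(x_0)\ \tau^{-3/2}\int_0^1e^{-t/\tau}(B^k_t-B^k_0)\,dt.
\]
The scalar coefficients in $G$ are independent centered Gaussian variables, independent of $\cF_0$, whose variance tends to $1/2$. By (H2), the matrices $k^\perp\otimes k$ span the space $\mathfrak{sl}_2$ of traceless matrices. Also $e_k^2+e_{-k}^2=1$. So, given $\cF_0$, the matrix $G$ has a density on $\mathfrak{sl}_2$ bounded by $Ce^{-|G|^2/C}$, uniformly in $x_0$ and $\tau$.

\smallskip\noindent\emph{Step 2.} Consider the image of $P$ under the map $(Y,W)\mapsto(\tau^{-3/2}(Y-\tau A_0W),W)$. Choose an $\cF_0$-measurable orthonormal basis of it, and write this basis as a $4\times2$ matrix with blocks $\bY$ and $\bW$. By \eqref{G}, on $E_1$ we have
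\[
s_2(\bY-G\bW)\le C\tau^{3/10}.
\]
The set of orthonormal pairs in $\R^4$ is compact. Hence the conditional probability of this event tends to zero, uniformly, provided that for each pair the polynomial
\[
G\mapsto\det(\bY-G\bW)=\det\bY-\tr(G\,\bW\adj\bY)+\det G\,\det\bW
\]
does not vanish identically on $\mathfrak{sl}_2$.

Suppose that it does. Then $\det\bY=\det\bW=0$, and $\bW\adj\bY$ is a singular multiple of the identity, hence zero. The $4\times2$ matrix has rank two, so $\bY$ has rank one. The range of $\adj\bY$ is then the kernel of $\bY$, and $\bW$ vanishes on it. This contradicts the rank being two. The proofs of Proposition \ref{block} and of Theorem \ref{main} are complete. \qed

\section{Beyond two dimensions and weak inertia}\label{s9}

We close with the limits of the result. Nothing in this section is claimed as a theorem.

\subsection{Three dimensions}

For the three-dimensional Navier--Stokes equations, no analogue of Theorem \ref{CR} is available. For the hyperviscous model of \cite{BBP2}, we expect the arguments of Sections \ref{s6} and \ref{s8} to adapt. The pointwise identity $\tr A^3=0$ would be replaced by $\int\tr(\nabla u)^3\,dx=0$. Section \ref{s7} uses that a single curve fills the expanding direction. With two positive exponents, one would have to follow surfaces instead.

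\subsection{Larger Stokes numbers and finer statistics}

The threshold $\tau_0$ depends on the viscosity, and we have no estimate of this dependence. Simulations suggest that fractal clustering in position space disappears above a critical Stokes number \cite{Bec}; our method is perturbative and does not reach that transition. We also do not prove that the physical steady state is unique, or that the Kaplan--Yorke formula is exact at fixed $\tau$. Finally, the correlation dimension is predicted to have twice the codimension found here \cite{Fou}. Proving this would require exponential moments of the sums $\sum_jD_j$, whereas Lemma \ref{typical} only describes their typical size.

\end{document}
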